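\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{de}{Definition}[section]
\newtheorem{nott}{Notation}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newenvironment{pf}{\par\noindent\emph{Proof.} }{\hfill$\Box$\par\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\Hk}{\mathcal{H}^k}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\inte}{\mathrm{int}\,}
\newcommand{\res}{\,\llcorner\,}

\title{An Asymptotic Formula for the Higher Waists of Riemannian Manifolds in Every Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we prove the Weyl law conjectured by M.~Gromov for the higher waists (the volume spectrum) of a compact Riemannian manifold, for mod $2$ cycles of arbitrary codimension. The main tool is a localization on convex pieces with centers, resembling the one in \cite{mem} and used here to bound waists from above. Our theorem extends those of Liokumovich--Marques--Neves, Guth--Liokumovich and Staffa.
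\end{abstract}

\section{Introduction}

Weyl's law says that the large eigenvalues of the Laplacian of a compact manifold depend, to first order, only on its dimension and its volume. Eigenvalues are min-max values of an energy. If functions are replaced by $k$-dimensional cycles and energy by volume, the first min-max value is the waist of the manifold. The following ones are the higher waists $\omega_p$, also called widths.

Gromov \cite{grspec,grwst} and L.~Guth \cite{guth} showed that in dimension $n$ these numbers grow like $p^{(n-k)/n}$, and Gromov conjectured in \cite{grwst} that they obey a Weyl law. Y.~Liokumovich, F.~Marques and A.~Neves \cite{lmn} proved the conjecture for $k=n-1$, and for all $k$ in contractible Euclidean domains. For $1$-cycles it was proved by Guth and Liokumovich \cite{gl} when $n=3$, and by B.~Staffa \cite{staffa} for all $n$. To our knowledge, it has remained open on Riemannian manifolds whenever $2\leq k\leq n-2$.

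In this paper we prove the conjecture for all $k$. The method resembles the localization in codimension greater than one which Y.~Memarian \cite{mem}, following \cite{grwst}, applies to uniformly convex spheres. He cuts the space into convex pieces, gives each piece a center determined by the measure it carries, makes an estimate on each piece, and shows that the exceptional pieces are negligible. In his argument a Borsuk--Ulam theorem, with enough parameters, forces one fiber through all the centers. Our count goes in the opposite direction: with $m$ parameters, centers which avoid the mass of a cycle can be chosen in all but $m$ of the pieces.

We first define the higher waists. Throughout, $1\leq k\leq n-1$ and $d=n-k$. Manifolds and domains are compact and connected, and coefficients are in $\Z_2$.

\begin{nott}[Cycles]
Let $M$ be a Riemannian $n$-manifold, or a Lipschitz domain in one. We denote by $\mathcal{Z}_k(M)$ the space of flat $k$-chains of finite mass in $M$ with boundary supported in $\partial M$, modulo chains in $\partial M$, with the flat topology. The mass measure of $T$ in the interior of $M$ is $\|T\|$, and its total mass is $\M(T)$.
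\end{nott}

\begin{de}[Higher waists, see \cite{guth,lmn}]
A \emph{family} in $M$ is a continuous map $F:X\to\mathcal{Z}_k(M)$, $x\mapsto F_x$, defined on a compact polyhedron, which has no concentration of mass:
$$\lim_{r\to0}\ \sup_{x,y}\|F_x\|(B(y,r))=0 .$$
Let $\alpha(F)\in H^d(X)$ be the pull-back of Almgren's fundamental class (see Section 2). We call $F$ a \emph{$p$-sweepout} if $\alpha(F)^p\neq0$, and we set
$$\omega_p(M)=\inf\Big\{\sup_{x\in X}\M(F_x)\ \Big|\ F\text{ is a $p$-sweepout of }M\Big\}.$$
\end{de}

Here is the main result.

\begin{theo}\label{main}
There is a constant $a_{n,k}\in(0,\infty)$ such that for every compact Riemannian $n$-manifold $M$, with or without boundary,
$$\lim_{p\to\infty}\ \omega_p(M)\,p^{-\frac{n-k}{n}}=a_{n,k}\,\vol(M)^{\frac kn}.$$
\end{theo}

Section 2 collects the known results which we use, and Section 3 outlines the proof, which occupies Sections 4 to 7. The last two sections discuss the method, its relation with earlier work, and two consequences.

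\section{Preliminaries}

For flat chains we refer to \cite{fleming,federer}. A mod $2$ flat chain $T$ of finite mass is a rectifiable set with multiplicity one. Hence, for every $C^1$ map $\Phi$,
\begin{equation}\label{basic}
\|T\|\leq\Hk,\qquad \|\Phi_\#T\|\leq\Phi_*\big(|D\Phi|^k\,\|T\|\big),
\end{equation}
where $\Hk$ is the Hausdorff measure and $|D\Phi|$ is the operator norm. A family is \emph{mass continuous} if it is continuous for the distance $\M(T-T')$. In this case $x\mapsto\|F_x\|$ is continuous in total variation.

If $B$ is a ball, $\mathcal{Z}_k(B)$ has the weak homotopy type of $K(\Z_2,d)$ by Almgren's theorem \cite{almgren,guth}, so $H^d(\mathcal{Z}_k(B))=\Z_2$. To define $\alpha(F)$, restrict the cycles $F_x$ to a ball $B\subset M$ and pull back the generator. The value of this class on a $d$-cycle of $X$ is the degree with which the corresponding $F_x$ sweep out $M$, so it does not depend on $B$. In particular, two families parametrized by $X$ have the same class as soon as a diffeomorphism identifies their restrictions to two small balls.

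We use two results of \cite{lmn}. The second one rests on the bounds of Gromov and Guth.

\begin{theo}[Liokumovich--Marques--Neves]\label{known}
(a) For every family $F$ and every $\eta>0$ there is a mass continuous family $F'$, homotopic to $F$, with $\sup\M(F'_x)\leq\sup\M(F_x)+\eta$.

(b) The limit $a_{n,k}=\lim_{p\to\infty}\omega_p([0,1]^n)\,p^{-d/n}$ exists and belongs to $(0,\infty)$.
\end{theo}

\emph{Remark.} One sometimes asks that relative cycles have boundaries of finite mass. Such cycles are dense for the mass distance, by slicing near $\partial M$, and by Almgren's interpolation the two conventions give the same waists.

\medskip

The lower bound in Theorem \ref{main} is known. It comes from the following statement of Borsuk--Ulam type \cite{grwst,guth,lmn}, which provides one cycle that is large in all the pieces of a partition.

\begin{lem}\label{ls}
Let $D_1,\dots,D_q\subset M$ be Lipschitz domains with disjoint interiors and let $p_1+\dots+p_q\leq p$. For every mass continuous $p$-sweepout $F$ of $M$ there is $x\in X$ such that $\|F_x\|(\inte D_i)\geq\omega_{p_i}(D_i)$ for all $i$. Consequently $\omega_p(M)\geq\sum_i\omega_{p_i}(D_i)$.
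\end{lem}

\begin{pf}
Otherwise the open sets $X_i=\{x\mid\|F_x\|(\inte D_i)<\omega_{p_i}(D_i)\}$ cover $X$. After a subdivision, $X$ is a union of subcomplexes $Y_i\subset X_i$. Restricting the cycles to $D_i$ shows that $\alpha(F)^{p_i}$ vanishes on $Y_i$. Thus $\alpha(F)^p=0$, a contradiction. The last assertion follows from Theorem \ref{known}(a).
\end{pf}

\begin{cor}\label{lower}
(a) For every $M$, $\liminf\omega_p(M)p^{-d/n}\geq a_{n,k}\vol(M)^{k/n}$.

(b) If the formula of Theorem \ref{main} holds for $M$, it holds for every smooth domain $D\subset M$. In particular it holds for all smooth domains of $\R^n$.
\end{cor}

\begin{pf}
Put $V=\vol(M)$. Fill $M$, up to volume $\varepsilon$, with finitely many disjoint domains $D_i$ which are $(1+\varepsilon)$-biLipschitz to Euclidean cubes. Take $p_i=\lfloor p\,\vol(D_i)/V\rfloor$. By Theorem \ref{known}(b) and scaling, for large $p$,
$$\omega_{p_i}(D_i)\geq(1-O(\varepsilon))\,a_{n,k}\,\vol(D_i)\,(p/V)^{d/n}.$$
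Lemma \ref{ls} gives (a). For (b), fill only $M\smallsetminus D$ in this way, and add $D$ as one more piece, with an index $q$, where $p=\lceil qV/\vol(D)\rceil$. Letting $q\to\infty$ and then $\varepsilon\to0$, we get
$$a_{n,k}V\geq\limsup_{q\to\infty}\ \omega_q(D)\,(q/\vol(D))^{-d/n}+a_{n,k}(V-\vol(D)).$$
This is the upper bound for $D$.
\end{pf}

\section{Scheme of proof of Theorem \ref{main}}

It remains to construct efficient sweepouts of a closed manifold. We shall prove the following comparison, in which
$$\kappa=1-\frac{k}{n-1}+\frac1{n^2}.$$
Note that $0<\kappa<d/n$, because $\frac{k}{n-1}-\frac kn=\frac k{n(n-1)}>\frac1{n^2}$.

\begin{theo}\label{compare}
Let $M$ be closed and $\varepsilon>0$. There are a smooth domain $\Omega\subset\R^n$ with $\vol(\Omega)\leq(1+\varepsilon)\vol(M)$ and a constant $A$ with the following property. Let $m\geq1$ and $\dim X\leq m$. For every mass continuous family $F:X\to\mathcal{Z}_k(\Omega)$ there is a family $E:X\to\mathcal{Z}_k(M)$ such that $\alpha(E)=\alpha(F)$ and
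$$\M(E_x)\leq(1+\varepsilon)\,\M(F_x)+A\,m^{\kappa}\qquad\text{for all }x\in X.$$
\end{theo}

We triangulate $M$ by almost flat simplices and lay them out inside $\Omega$. Let $H$ be the $(n-1)$-skeleton of $M$. The steps are these.
\begin{itemize}
\item Move $F$ by one diffeomorphism of $\Omega$ which hardly increases lengths, so that all the cycles have very little mass near the boundaries of the simplices (Section 4).
\item Copy the cycles to the simplices of $M$ and close them up by chains lying in $H$. We ask for no bound on the mass of these chains (Section 5).
\item Cover $H$ by small cubes and choose a center for each of them by means of the mass it contains. Project away from these centers onto $k$-dimensional grids, where the mass of $H$ cancels mod $2$. The choice of a center fails in $O(m)$ cubes only.
\item Subdivide the exceptional cubes and start again. After a bounded number of rounds, the exceptional cubes are so small that they can be collapsed to points (Section 6). The mass which was near $H$ but not on it has been multiplied by a constant, and this is harmless by the first step.
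\end{itemize}

\section{Moving mass away from a hypersurface}

We say that a diffeomorphism $h$ \emph{expands by $\Lambda$} at $y$ if $|Dh(y)\xi|\geq\Lambda|\xi|$ for all vectors $\xi$. The building block of this section is the corrugation of Nash and Kuiper \cite{nash,kuiper}, extended to the ambient space.

\begin{lem}\label{corr}
There are $C,s_0>0$, depending only on $n$, with the following property. Let $S\subset\R^n$ be a smooth closed hypersurface, $W$ a neighborhood of $S$, $e$ a unit vector and $0<s<s_0$. There is a diffeomorphism $h$ of $\R^n$, supported in $W$, such that $|Dh-I|\leq Cs$ everywhere and, at the points of $S$,
$$|Dh\,\xi|^2\geq(1-s^3)|\xi|^2+\frac{s^2}{8}\langle e,\xi\rangle^2\qquad\text{for all }\xi\in\R^n.$$
\end{lem}

\begin{pf}
For $y\in S$, let $\nu(y)$ be the outer unit normal and $\tau(y)$ the tangential part of $e$. Put $\theta=\langle e,y\rangle/\rho$, where $\rho>0$ is small. Fix a smooth function $\chi$ supported in $(-1,1)$ and equal to $1$ near $0$. Let $h=\mathrm{id}+v$, where
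$$v(y+t\nu)=\chi(t/\rho)\Big(\rho s\sin\theta\ \nu-\frac{\rho s^2}{8}\sin2\theta\ \tau+ts\,(\nu-\cos\theta\ \tau)\Big)$$
and $v=0$ outside the $\rho$-neighborhood of $S$. Derivatives of $\nu$ and $\tau$ contribute $O(\rho)$ to $Dv$, with a constant depending on $S$. So $|Dv|\leq Cs$ for small $\rho$, and $h$ is a diffeomorphism if $Cs_0<1$.

At a point of $S$, write $\xi=\eta+b\nu$ with $\eta$ tangent, and put $l=\langle\tau,\eta\rangle$. Up to $O(\rho)|\xi|$, the vector $Dh\,\xi$ equals
$$\eta-\Big(\frac{s^2}{4}l\cos2\theta+bs\cos\theta\Big)\tau+\big(b(1+s)+sl\cos\theta\big)\nu .$$
Since $\cos^2\theta-\frac12\cos2\theta=\frac12$, the square of its length is at least
$$|\xi|^2+(2s+s^2)b^2+2s^2bl\cos\theta+\frac{s^2}{2}l^2\ \geq\ |\xi|^2+\frac{s^2}{4}(l^2+b^2).$$
Here we used $2|bl|\leq l^2/4+4b^2$ and $s\leq1/2$. Finally $\langle e,\xi\rangle^2\leq2(l^2+b^2)$, and the error is less than $s^3|\xi|^2$ for small $\rho$.
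\end{pf}

\begin{lem}\label{expand}
Let $S$ be a finite union of smooth closed hypersurfaces in the interior of a domain $\Omega\subset\R^n$. For all $0<\varepsilon<1/2$ and $\Lambda>1$ there is a diffeomorphism, supported in the interior of $\Omega$, which expands by $1-\varepsilon$ everywhere and by $\Lambda$ on a neighborhood of $S$.
\end{lem}

\begin{pf}
Suppose first that $S$ is a single hypersurface. Apply Lemma \ref{corr} with the vectors $e_1,\dots,e_n$ of an orthonormal basis in turn, each time to the current image of $S$. The successive images of a unit vector $\xi$ differ from $\xi$ by $O(s)$. Hence the composition $h$ satisfies $|Dh-I|=O(s)$ everywhere and, on $S$,
$$|Dh\,\xi|^2\geq1+\frac{s^2}{8}\sum_i\langle e_i,\xi\rangle^2-O(s^3).$$
The constants depend only on $n$. Fixing $s$ small, we get a number $\lambda=\lambda(n,\varepsilon)>1$ with the following property. For \emph{every} smooth closed hypersurface there is a diffeomorphism, supported in any prescribed neighborhood of it, which expands by $1-\varepsilon$ everywhere and by $\lambda$ on the hypersurface.

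Now suppose that $h_j$, $j\geq1$, expands by $1-\varepsilon$ everywhere and by $\lambda^j$ on $S$. It expands by $1$ on a neighborhood $W$ of $S$. Choose $h$ as above for the hypersurface $h_j(S)$, supported in $h_j(W)$, and put $h_{j+1}=h\circ h_j$. This map expands by $\lambda^{j+1}$ on $S$ and by $1-\varepsilon$ on $W$, and it equals $h_j$ outside $W$. So the loss does not accumulate, and we stop when $\lambda^j>\Lambda$.

If $S$ is a union of $q$ hypersurfaces, treat their current images one after the other, with the parameters $\varepsilon/q$ and $2\Lambda$.
\end{pf}

\section{Transplanting a Euclidean family}

Let $M$ be closed and smoothly triangulated. Suppose that for each $n$-simplex $\sigma$ we are given an affine bijection $A_\sigma:\sigma\to\Delta_\sigma$, where the $\Delta_\sigma$ are disjoint simplices in the interior of a domain $\Omega\subset\R^n$.

\begin{lem}\label{transplant}
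Let $F$ be a mass continuous family in $\Omega$. For almost every small $v\in\R^n$ there is a mass continuous family $E$ in $M$ such that, for all $x$ and $\sigma$, the map $A_\sigma+v$ sends $E_x\res\inte\sigma$ to $F_x\res\inte(\Delta_\sigma+v)$. In particular $\alpha(E)=\alpha(F)$.
\end{lem}

\begin{pf}
Let $\sigma'$ be $\sigma$ shrunk by the factor $1/2$ about its barycenter. Let $\gamma:M\to M$ be the Lipschitz map which dilates each $\sigma'$ onto $\sigma$ and projects $\sigma\smallsetminus\sigma'$ radially to $\partial\sigma$.

Since $\Omega$ is connected, the map $\bigcup\sigma'\to\inte\Omega$ given by the $A_\sigma\circ\gamma$ is null-homotopic. So it extends to a map $\phi:M\to\inte\Omega$. We can take $\phi$ affine on each simplex of a subdivision in which $\bigcup\sigma'$ is a full subcomplex. After a generic perturbation of the images of the other vertices, $\phi$ is injective on each simplex. Put $\phi_v=\phi+v$ and
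$$G_x=\sum_{\tau}\,(\phi_v|_\tau)^{-1}_{\#}\big(F_x\res\phi_v(\tau)\big),$$
where $\tau$ runs over the $n$-simplices of the subdivision. The chains $G_x$ depend continuously on $x$ in mass.

Let $(x_j)$ be a dense sequence in $X$. By Fubini's theorem and slicing, the following holds for almost every $v$, all $j$ and all $\tau$. The measure $\|F_{x_j}\|$ vanishes on $\phi_v(\partial\tau)$, and the boundary of $F_{x_j}\res\phi_v(\tau)$ is the sum of the slices of $F_{x_j}$ by the facets of $\phi_v(\tau)$. Each $(n-1)$-simplex of $M$ is a facet of exactly two simplices $\tau$, and their contributions to $\partial G_{x_j}$ are equal. Hence $\partial G_{x_j}=0$. By continuity, for every $x$ the chain $G_x$ is a cycle and $\|F_x\|$ vanishes on the sets $\phi_v(\partial\tau)$. Take $E_x=\gamma_\#G_x$.
\end{pf}

\section{Localization near the skeleton}

Embed the closed manifold $M$ isometrically in some $\R^N$. In this section $C$ denotes constants which depend only on $n$ and $N$. We write $Q(z,r)$ for the closed cube $\{y\mid|y-z|_\infty\leq r\}$, and $|\nu|$ for the total mass of a measure $\nu$. Our goal is the following.

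\begin{prop}\label{erase}
Let $H$ be the $(n-1)$-skeleton of a smooth triangulation of $M$. There are constants $m_0$ and $A$, depending on $M$ and $H$, with the following property. Let $m\geq m_0$, and put
$$r_0=m^{-1/(n-1)},\qquad U=\{y\in\R^N\mid \mathrm{dist}_\infty(y,H)<10r_0\}.$$
If $\dim X\leq m$ and $E:X\to\mathcal{Z}_k(M)$ is mass continuous, there is a family $E'$ in $M$ with $\alpha(E')=\alpha(E)$ and
$$\M(E'_x)\leq\|E_x\|(M\smallsetminus U)+C\,\|E_x\|(U\smallsetminus H)+A\,m^\kappa .$$
\end{prop}

The mass carried by $H$ does not appear on the right, and $C$ does not depend on $H$.

\subsection{A Smooth Projection to a Grid}

We need a smooth form of the projection of Federer and Fleming \cite{ff}. Let $\Gamma$ be the $k$-skeleton of the unit grid, i.e. the set of points of $\R^N$ with at least $N-k$ integer coordinates.

\begin{lem}\label{proj}
For $0<\rho<1/4$ there are a smooth map $\psi:\R^N\to\R^N$ and a continuous function $b:\R^N\to[0,1]$ with the following properties. Both $\psi-\mathrm{id}$ and $b$ are $\Z^N$-periodic, $|\psi(y)-y|_\infty\leq1$, and $\psi(y)\in\Gamma$ whenever $b(y)<1$. Moreover $G=(1+|D\psi|)^k$ satisfies
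$$\int_{[0,1]^N}G\leq C,\qquad\int_{[0,1]^N}bG\leq C\rho .$$
\end{lem}

\begin{pf}
Let $u(y)$ be the $(k+1)$-th smallest of the numbers $\mathrm{dist}(y_i,\frac12+\Z)$. Put
$$R(y)=c_0\Big(\sum_{|I|=k+1}\Big(\rho^2+\sum_{i\in I}\cos^2\pi y_i\Big)^{-1}\Big)^{-1/2},$$
where $I$ runs over subsets of $\{1,\dots,N\}$. This function is smooth and periodic, and $|\nabla R|\leq C$. For a suitable $c_0=c_0(N)$,
$$C^{-1}\max(\rho,u)\leq R\leq\tfrac12\max(\rho,u)\leq\tfrac14 .$$
Fix a smooth $\zeta:\R\to[-\frac12,\frac12]$ equal to $-\frac12$ on $(-\infty,-1]$ and to $\frac12$ on $[1,\infty)$. For $j\in\Z$ and $y_i\in[j,j+1]$, set
$$\psi_i(y)=j+\tfrac12+\zeta\Big(\frac{y_i-j-\frac12}{R(y)}\Big).$$
When $y_i$ is close to an integer, $\psi_i$ equals this integer. So $\psi$ is smooth, and $|D\psi|\leq C/R$. If $u(y)\geq\rho$, at least $N-k$ coordinates of $y$ are at distance at least $R(y)$ from $\frac12+\Z$, hence $\psi(y)\in\Gamma$. Let $b$ be a continuous function of $u$, equal to $1$ for $u\leq\rho$ and to $0$ for $u\geq2\rho$. Both integral bounds follow because $\{u\leq s\}$ has volume at most $Cs^{k+1}$ in the unit cube.
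\end{pf}

The map $\psi$ pushes points away from the centers of the cells of the grid and from the dual skeleton through them. We are free to translate the grid. The translation used in a given piece will be called the \emph{center} of that piece.

\subsection{Choice of the Centers}

A good center cannot in general be selected continuously. The next lemma is the general position argument behind Ostrand's theorem \cite{ostrand}. It shows that the jumps can be arranged so that at most $m$ of them occur at the same parameter.

\begin{lem}\label{centers}
Let $\dim X\leq m$. Suppose that for each $z$ in a finite set we are given an open cover $\{O_{z,c}\}_c$ of $X$. There are closed sets $T_z\subset X$, locally constant maps $c_z$ on $X\smallsetminus T_z$ with $x\in O_{z,c_z(x)}$, and continuous functions $\lambda_z,\theta_z,\beta_z:X\to[0,1]$, such that:
\begin{itemize}
\item $\lambda_z=0$ near $T_z$, $\ \lambda_z=1$ where $\theta_z>0$, and $\beta_z=1$ where $\theta_z<1$;
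\item at each point of $X$, at most $m$ of the functions $\beta_z$ are nonzero.
\end{itemize}
\end{lem}

\begin{pf}
Realize $X$ in a Euclidean space. Take a cubical grid so fine that the intersection of $X$ with any translate of a cell lies in a member of each cover. For each $z$, translate the grid by an independent generic vector, and let $T_z$ be the intersection of $X$ with the hyperplanes of this translate. Choose $c_z$ constant on each open cell.

The image of $X$ under $m+1$ linear forms has measure zero in $\R^{m+1}$. So no point lies in $m+1$ of the sets $T_z$. By compactness there is $\eta>0$ such that no point is within $4\eta$ of $m+1$ of them. Put $\delta_z=\mathrm{dist}(\cdot,T_z)/\eta$. Let $\lambda_z$, $\theta_z$, $\beta_z$ be $\delta_z-1$, $\delta_z-2$, $4-\delta_z$, truncated to $[0,1]$.
\end{pf}

\subsection{Passing From One Scale to the Next}

We split the mass into a part $\nu$, whose size is under control, and a part $w$, of which only the location is under control.

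\begin{de}[Deformations, controls, markings]
A \emph{deformation} is a collection of smooth maps $\Phi_x:\R^N\to\R^N$, $x\in X$, with $\Phi_x(y)$ and $D\Phi_x(y)$ continuous in $(x,y)$, such that $\Phi_x(U)\subset U$ and $\Phi_x=\mathrm{id}$ outside $U$.

Cycles $E_x$ of $\R^N$ are \emph{controlled} by $(\nu,w)$ if $\nu_x$ and $w_x$ are finite measures on $\overline U$, weakly continuous in $x$, and $\|E_x\|\res U\leq\nu_x+w_x$.

A \emph{marking} of $w$ of scale $r$ and size $B$ consists of a finite set $Z\subset r\Z^N$ and continuous functions $e_z:X\to[0,1]$, $z\in Z$. We require that for every $x$ at most $B$ of the $e_z(x)$ be nonzero, and that $w_x$ be concentrated on the union of the cubes $Q(z,r/2)$ with $e_z(x)=1$.
\end{de}

\begin{lem}\label{scale}
Let $\dim X\leq m$ and $K\geq2$. Let $E$ be controlled by $(\nu,w)$, where $w$ has a marking of scale $r$ and size $B$ with $Q(z,2r)\subset U$ for all $z\in Z$. Then there is a deformation $\Phi$ such that the cycles $\Phi_{x\#}E_x$ are controlled by a pair $(\nu',w')$ with
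$$|\nu'_x|\leq C\,(|\nu_x|+Br^k+1).$$
Moreover $w'$ has a marking of scale $r/K$ and size $(20K)^Nm$, whose points lie in $\bigcup_{z\in Z}Q(z,2r)$.
\end{lem}

\begin{pf}
Divide $Z$ into $4^N$ classes according to $z/r$ modulo $4$. Within one class, the open cubes $Q_z=\inte Q(z,2r)$ are disjoint. We treat the classes one after the other. In Steps 1 to 3, $z$ runs over a single class, and $E,\nu,w$ denote the output of the treatment of the previous classes. The functions $e_z$ are never changed.

Put $t=r/4^{N+1}$. Choose smooth functions $\chi'_z,\chi_z$ with values in $[0,1]$ as follows. The first is $1$ on $Q(z,r)$ and vanishes outside $Q(z,5r/4)$. The second is $1$ on $Q(z,5r/4)$, vanishes outside $Q(z,3r/2)$, and satisfies $|\nabla\chi_z|\leq C/r$.

\medskip
\emph{Step 1: the centers.} With the notation of Lemma \ref{proj}, for $c\in[0,1]^N$ let
$$P_z(x,c)=\int\chi_z(y)\,G(y/t-c)\,d\nu_x(y)+\int\chi_z(y)\,(bG)(y/t-c)\,dw_x(y).$$
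This is continuous in $x$. Its mean value in $c$ is at most $C\int\chi_z\,d\nu_x+C\rho\max_x|w_x|$. Choose $\rho$ so small that the last term is less than $1/\#Z$. Then, for each $z$, the open sets
$$O_{z,c}=\Big\{x\ \Big|\ P_z(x,c)<C\int\chi_z\,d\nu_x+\frac1{\#Z}\Big\}$$
cover $X$. Apply Lemma \ref{centers} to these covers.

\medskip
\emph{Step 2: the projection.} Write $y_z=y/t-c_z(x)$ and define
$$\Phi_x(y)=y+\sum_z\lambda_z(x)\,\chi_z(y)\,t\,\big(\psi(y_z)-y_z\big).$$
Each term vanishes for $x$ near $T_z$, so this is a deformation. It changes each coordinate by at most $t$, maps each $Q_z$ into itself, and is the identity elsewhere. Put $J=|D\Phi_x|^k$. On $Q_z$ we have $J\leq C(1+\chi_z(y)G(y_z))$ if $\lambda_z(x)>0$, and $J=1$ otherwise.

Put $s_z=e_z(x)\theta_z(x)$. When $s_z>0$, let $\Sigma_z=Q_z\cap t(c_z(x)+\Gamma)$. Then $\Hk(\Sigma_z)\leq Cr^k$. Consider the following functions, which are continuous in $(x,y)$:
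$$g=\sum_zs_z\,\chi'_z(y),\qquad g_0=\sum_zs_z\,\chi'_z(y)\,b(y_z).$$
We define the new pair by
\begin{eqnarray}
\tilde\nu_x&=&(\Phi_x)_*\big(J\nu_x+Jg_0\,w_x\big)+\sum_zs_z\,\Hk\res\Sigma_z,\nonumber\\
\tilde w_x&=&(\Phi_x)_*\big(J(1-g)\,w_x\big).\label{neww}
\end{eqnarray}
These measures are weakly continuous in $x$, since $\Sigma_z$ is locally constant off $T_z$ and $s_z$ vanishes near $T_z$. At most $B$ of the $s_z$ are nonzero. So, by Step 1,
\begin{equation}\label{onecolor}
|\tilde\nu_x|\leq C|\nu_x|+C\sum_{\lambda_z(x)>0}P_z(x,c_z(x))+CBr^k\leq C\,(|\nu_x|+Br^k+1).
\end{equation}

\medskip
\emph{Step 3: cancellation.} We check that $(\tilde\nu,\tilde w)$ controls $\tilde E_x=\Phi_{x\#}E_x$. Put $\mu=\|E_x\|\res U$ and $f=g-g_0$. On $Q_z$ we have $0\leq f\leq s_z$. If $f(y)>0$ for some $y\in Q_z$, then $\lambda_z(x)=\chi_z(y)=1$ and $b(y_z)<1$, so that $\Phi_x(y)\in\Sigma_z$. We claim that
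\begin{equation}\label{cancel}
\|\tilde E_x\|\res U\leq(\Phi_x)_*\big(J(1-f)\mu\big)+\sum_zs_z\,\Hk\res\Sigma_z .
\end{equation}
Away from the sets $\Sigma_z$ this is the second inequality of (\ref{basic}), because $f$ vanishes on the preimage. On $\Sigma_z$, a convex combination of the two inequalities of (\ref{basic}) gives
$$\|\tilde E_x\|\leq s_z\Hk+(1-s_z)(\Phi_x)_*(J\mu).$$
The preimage of $\Sigma_z$ lies in $Q_z$, where $1-s_z\leq1-f$. This proves (\ref{cancel}). Since
$$(1-f)\mu\leq\nu_x+g_0w_x+(1-g)w_x,$$
the right-hand side of (\ref{cancel}) is at most $\tilde\nu_x+\tilde w_x$.

\medskip
\emph{Step 4: the exceptional pieces.} Let $\Phi$ now be the composition of the $4^N$ deformations, and let $(\nu',w')$ be the last pair. The bound on $|\nu'_x|$ follows from (\ref{onecolor}).

By (\ref{neww}), $w'_x$ is the image under $\Phi_x$ of the original measure $w_x$ multiplied by a density. At a point $y$, this density contains one factor $1-g$ for each class, evaluated at the position reached by $y$ when that class is treated. Almost every $y$ lies in a cube $Q(z,r/2)$ with $e_z(x)=1$. The total displacement is at most $4^Nt=r/4$, so all the successive positions of $y$ lie in $Q(z,r)$. The factor for the class of $z$ is therefore $1-\theta_z(x)$, which vanishes unless $\beta_z(x)=1$. Thus $w'_x$ is concentrated on the cubes $Q(z,r)$ with $\beta_z(x)=1$.

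Let $Z'$ be the set of points of $(r/K)\Z^N$ in $\bigcup_{z\in Z} Q(z,2r)$, and put
$$e_{z'}=\max\{\beta_z\mid z\in Z,\ z'\in Q(z,2r)\}.$$
Each $Q(z,r)$ is covered by the cubes $Q(z',r/2K)$ with $z'\in Z'\cap Q(z,2r)$, and there are at most $(5K)^N$ such points $z'$. For each $x$, at most $4^Nm$ of the $\beta_z(x)$ are nonzero. So this is the required marking.
\end{pf}

\subsection{End of the Proof of Proposition \ref{erase}}

Start with $\nu_x=\|E_x\|\res(U\smallsetminus H)$ and $w_x=\|E_x\|\res H$, which are continuous in $x$ because $E$ is mass continuous. Let $Z$ consist of the $z\in r_0\Z^N$ such that $Q(z,r_0/2)$ meets $H$, and let $e_z=1$. This is a marking of size at most $A_0r_0^{-(n-1)}=A_0m$, where $A_0$ depends on $H$. Put
$$K=m^{1/(Nn^2)},\qquad L=2Nn^2,\qquad r_l=r_0K^{-l},\qquad B=(A_0+20^N)\,m^{1+1/n^2}.$$
We take $m_0$ so large that $K\geq2$, and apply Lemma \ref{scale} at the scales $r_0,\dots,r_{L-1}$. All the markings have size at most $B$. Their points stay within $r_0/2+2\sum r_l\leq5r_0$ of $H$ for the norm $|\cdot|_\infty$, so the cubes $Q(z,2r_l)$ lie in $U$. The number $L$ depends only on $n$ and $N$. We therefore obtain cycles controlled by a pair $(\nu',w')$ with
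\begin{equation}\label{nubound}
|\nu'_x|\leq C\big(\|E_x\|(U\smallsetminus H)+Br_0^k+1\big),\qquad Br_0^k=(A_0+20^N)\,m^\kappa ,
\end{equation}
and a marking $(e_z)$ of $w'$ of size $B$ and scale $r_L=r_0m^{-2}$. For large $m$ we have $2Br_L\leq r_0$.

The remaining cubes can now be collapsed. Let $\varphi:\R\to[0,1]$ be smooth, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. Define $v_x:\R^N\to\R^N$ by
$$v_{x,i}(y)=\int_{-\infty}^{y_i}\Big(1-\prod_z\Big(1-e_z(x)\,\varphi\Big(\frac{s-z_i}{r_L}\Big)\Big)\Big)\,ds .$$
Then $|v_x|_\infty\leq2Br_L\leq r_0$ and $|Dv_x|\leq1$. Moreover $Dv_x=I$ on every cube $Q(z,r_L/2)$ with $e_z(x)=1$. Let $\chi$ be a smooth cutoff, equal to $1$ where $\mathrm{dist}_\infty(\cdot,H)\leq7r_0$ and to $0$ where $\mathrm{dist}_\infty(\cdot,H)\geq8r_0$, with $|\nabla\chi|\leq C/r_0$. The deformation $y\mapsto y-\chi(y)v_x(y)$ has derivative bounded by $C$, and this derivative vanishes $w'_x$-almost everywhere. So, if $\Psi$ denotes the composition of all our deformations, (\ref{basic}) gives
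$$\|\Psi_{x\#}E_x\|(U)\leq C|\nu'_x| .$$
Outside $U$ nothing has changed.

For large $m$, the nearest point projection $\pi$ to $M$ is smooth near $M\cup\overline U$ and satisfies $|D\pi|\leq2$ there. Put $E'_x=(\pi\circ\Psi_x)_\#E_x$. The announced bound follows from (\ref{nubound}). The cycles $E'_x$ and $E_x$ agree on a fixed ball away from $H$, so $\alpha(E')=\alpha(E)$.

It remains to see that $E'$ is a family. It is continuous in the flat topology by the homotopy formula. Multiply $\|E_x\|$ by the Jacobian of $\pi\circ\Psi_x$ along the tangent planes of $E_x$, and push it forward by this map. The resulting measures dominate $\|E'_x\|$. They are weakly continuous in $x$, since $E$ is mass continuous and $\Psi_x$ is continuous in $C^1$. They have no atoms, by the area formula. As $X\times M$ is compact, there is no concentration of mass. This proves Proposition \ref{erase}.

\section{Proof of Theorem \ref{main}}

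\subsection{Proof of Theorem \ref{compare}}

Fix the embedding $M\subset\R^N$, and with it the constant $C$ of Proposition \ref{erase}. Let $\delta>0$ be small. Take a fine subdivision of a smooth triangulation and freeze the metric at one point of each $n$-simplex. This gives affine maps $A_\sigma:\sigma\to\Delta_\sigma\subset\R^n$ which distort lengths by a factor at most $1+\delta$. Place the $\Delta_\sigma$ disjointly, join them by arcs, and let $\Omega$ be a thin smooth neighborhood of the union. We can arrange that $\vol(\Omega)\leq(1+\delta)^{n+1}\vol(M)$.

Every facet of every $\Delta_\sigma$ lies in a smooth closed hypersurface of $\inte\Omega$. Choose $\Lambda>1$ with $C\Lambda^{-k}\leq\delta$. Lemma \ref{expand} gives a diffeomorphism $h$ of $\Omega$ which expands by $1-\delta$ everywhere, and by $\Lambda$ on an open neighborhood $W$ of $\bigcup\partial\Delta_\sigma$. None of these choices depends on $F$ or $m$.

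Given $F$, put $F'_x=(h^{-1})_\#F_x$. Then $\alpha(F')=\alpha(F)$ and, by (\ref{basic}),
$$\M(F'_x)\leq(1-\delta)^{-k}\,\M(F_x),\qquad\|F'_x\|(W)\leq\Lambda^{-k}\,\M(F_x).$$
Suppose that $m$ is larger than a threshold depending only on the above choices, and that $v$ is small. Then $A_\sigma+v$ maps $U\cap\sigma$ into $W$ for each $\sigma$. The family $E$ obtained from $F'$ by Lemma \ref{transplant} therefore satisfies
\begin{eqnarray*}
\|E_x\|(M\smallsetminus U)&\leq&(1+\delta)^k(1-\delta)^{-k}\,\M(F_x),\\
\|E_x\|(U\smallsetminus H)&\leq&(1+\delta)^k\Lambda^{-k}\,\M(F_x).
\end{eqnarray*}
Proposition \ref{erase} gives a family $E'$ with $\alpha(E')=\alpha(F)$ and
$$\M(E'_x)\leq(1+\delta)^k\big((1-\delta)^{-k}+\delta\big)\,\M(F_x)+A\,m^\kappa .$$
For small $\delta$ this is the assertion. If $m$ is below the threshold, we replace it by the threshold and enlarge $A$.

\subsection{End of the Proof of Theorem \ref{main}}

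Let $M$ be closed, and let $\Omega$ be given by Theorem \ref{compare}. By Theorem \ref{known}(a), there is a mass continuous $p$-sweepout $F$ of $\Omega$ whose cycles have mass at most $\omega_p(\Omega)+1$. The class $\alpha(F)^p$ has degree $dp$, so it stays nonzero on the $dp$-skeleton of $X$. Applying Theorem \ref{compare} on this skeleton, we get
$$\omega_p(M)\leq(1+\varepsilon)(\omega_p(\Omega)+1)+A\,(dp)^\kappa .$$
Since $\kappa<d/n$, Corollary \ref{lower}(b) for $\Omega$ yields
$$\limsup_{p\to\infty}\omega_p(M)\,p^{-d/n}\leq(1+\varepsilon)^{1+k/n}\,a_{n,k}\,\vol(M)^{k/n}.$$
Let $\varepsilon$ tend to $0$. Together with Corollary \ref{lower}(a), this proves the theorem for closed manifolds. A manifold with boundary is isometric to a smooth domain of a closed manifold, so the general case follows from Corollary \ref{lower}(b).

\section{Why are several scales needed?}

One might hope to find good centers in all the pieces at once. Suppose that this were possible throughout a ball. Up to a negligible error, the projected cycles would lie there in finitely many fixed grids. Such a family cannot sweep out the ball. So exceptional pieces must exist, for the same topological reason that produces a fiber through the centers in \cite{grwst,mem}.

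The scale $r_0$ is the one at which the number of cubes meeting $H$ is comparable to $m$. At this scale the exceptional cubes may cover $H$, and collapsing them is out of the question. On the other hand, a grid of scale $r_L$ along the whole of $H$ is far too large. At the intermediate scales we only pay for grids inside the exceptional cubes of the previous scale, and their number does not grow from one round to the next.

Each round costs a constant factor near $H$, whereas a Weyl law tolerates only a factor $1+\varepsilon$. One could try to move $H$ to a place where $E_x$ has little mass, but this place would depend on $x$. Lemma \ref{expand} avoids the difficulty, since it treats all cycles with one map.

\section{Comparison with earlier results and two consequences}

In codimension one, the sweepouts of the simplices are glued in \cite{lmn} by writing cycles as boundaries of regions. The mass added along $H$ is then bounded by the volume of $H$. No such bound exists in higher codimension. Guth and Liokumovich \cite{gl} showed that the Weyl law would follow from parametric versions of the coarea and isoperimetric inequalities, and this is the route taken for $1$-cycles in \cite{gl,staffa}. We neither use nor prove these two inequalities, since we allow an arbitrary mass on $H$ and remove it afterwards. The cancellation on a grid is the ``bend and cancel'' device of Guth \cite{guth}, who applies it with a fixed grid to families of parallel planes. Our method gives no information on the value of $a_{n,k}$.

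As a first consequence, almost optimal sweepouts contain equidistributed cycles.

\begin{prop}
Let $F^p$ be mass continuous $p$-sweepouts of $M$ such that $\sup_x\M(F^p_x)/\omega_p(M)\to1$. There are parameters $x_p$ such that $\|F^p_{x_p}\|/\omega_p(M)$ converges weakly to the normalized volume of $M$.
\end{prop}

\begin{pf}
Take the domains $D_i$ in the proof of Corollary \ref{lower}(a) of diameter at most $\varepsilon$. By Lemma \ref{ls} and Theorem \ref{main}, for large $p$ there is $x$ such that $\|F^p_x\|/\omega_p(M)$ gives each $D_i$ a mass at least $(1-O(\varepsilon))\vol(D_i)/\vol(M)$. The total mass of this measure is at most $1+o(1)$. Let $\varepsilon$ tend to $0$ slowly with $p$.
\end{pf}

Theorem \ref{compare} preserves the class $\alpha$ itself, so it also applies to the min-max problems of \cite{guth} which involve Steenrod squares. Let $\Theta\in H^j(K(\Z_2,d))$, $j>0$, be a nonzero cohomology operation. Define $\omega_p^\Theta$ by replacing the condition $\alpha(F)^p\neq0$ with $\Theta(\alpha(F))^p\neq0$.

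\begin{prop}
There is $a^\Theta_{n,k}\in(0,\infty]$ such that for every compact Riemannian $n$-manifold $M$,
$$\lim_{p\to\infty}\omega_p^\Theta(M)\,p^{-d/n}=a^\Theta_{n,k}\,\vol(M)^{k/n}.$$
\end{prop}

\begin{pf}
Lemma \ref{ls} holds for $\omega_p^\Theta$ with the same proof. Cutting the unit cube into $l^n$ equal cubes gives $\omega_p^\Theta([0,1]^n)\geq l^{d}\,\omega_q^\Theta([0,1]^n)$ whenever $p\geq ql^n$. Hence $\omega_p^\Theta([0,1]^n)p^{-d/n}$ converges to its supremum $a^\Theta_{n,k}$. This is positive because $\omega_1^\Theta\geq\omega_1>0$. If it is infinite, the proof of Corollary \ref{lower}(a) gives the result. If it is finite, Corollary \ref{lower} and Section 7.2 apply unchanged, with the $jp$-skeleton in place of the $dp$-skeleton.
\end{pf}

\end{document}
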